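\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{princ}[thm]{Principle}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\D{\mathcal{D}}
\def\K{\mathcal{K}}
\def\cS{\mathcal{S}}
\def\cH{\mathcal{H}}
\def\eps{\varepsilon}
\def\ZFC{\textup{\textsf{ZFC}}}
\def\CH{\textup{\textsf{CH}}}
\def\CAP{\textup{\textsf{CAP}}}
\def\REF{\textup{\textsf{REF}}}

\begin{document}
\title[On the Erd\H{o}s--Volkmann ring problem]{On the logical properties of the Erd\H{o}s--Volkmann ring problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Erd\H{o}s--Volkmann ring problem, which asks whether a subring of $\R$ can have Hausdorff dimension strictly between $0$ and $1$. Edgar--Miller and Bourgain showed that no Borel subring does, while Davies and Mauldin obtained such subrings from the Continuum Hypothesis. This leaves the question whether $\ZFC$ alone provides one. We show that it does not: consistently, \emph{every} subring of $\R$ has dimension $0$ or $1$. The ring problem is therefore independent of $\ZFC$. In fact, our model satisfies a sum-product theorem for arbitrary sets of reals, which we derive from two combinatorial principles, called $\CAP$ and $\REF$. To obtain both principles at once, we use forcing and a sampling argument loosely resembling the method with which Normann and Sanders construct a weak realiser for the Vitali covering theorem.
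\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Some things do not come in halves, and the ring of real numbers has long been suspected to be one of them. The additive group of reals is not: Erd\H{o}s and Volkmann showed in 1966 that it has Borel subgroups of every Hausdorff dimension in $[0,1]$ (\cite{EV}). Their construction does not survive multiplication, which led to the following question, known as the \emph{ring problem}.
\begin{quote}
Is there a subring of $\R$ whose Hausdorff dimension lies strictly between $0$ and $1$?
\end{quote}
For Borel rings the answer is negative. Falconer excluded dimensions above $1/2$ (\cite{Fal}), and Edgar--Miller (\cite{EM}) and Bourgain (\cite{Bou03}) independently settled the Borel case in 2003. For arbitrary rings, the known results point the other way. Davies found a construction based on the Continuum Hypothesis $\CH$, which Mauldin completed to obtain subfields of every dimension in $[0,1]$ (\cite{Mau}). To the best of our knowledge, it has remained open whether such examples exist in $\ZFC$. This paper answers that question.

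\begin{thm}\label{main}
If $\ZFC$ is consistent, then so is $\ZFC$ together with $2^{\aleph_0}=\aleph_2$ and the statement that every subring of $\R$ has Hausdorff dimension $0$ or $1$. Hence the existence of a subring, or subfield, of intermediate dimension is independent of $\ZFC$.
\end{thm}

In Section \ref{RING}, we introduce the principles $\CAP$ and $\REF$. The former says that any $\aleph_1$ reals can be captured by fairly short lists at all scales. The latter says that a set escaping all tests of a much narrower kind has a subset of size at most $\aleph_1$ that does the same. Together they imply that $E+E+E\cdot E+E\cdot E$ has larger dimension than $E$, for \emph{any} $E\subset[0,1)$ of intermediate dimension (Theorem \ref{sumprod}).

\smallskip

In Section \ref{FORCE}, we construct a model of both principles. The difficulty is to add the lists required by $\CAP$ without adding the tests forbidden by $\REF$. Normann and Sanders meet a similar difficulty in \cite[\S4]{NS}, where they add a realiser for the Vitali covering theorem to the Suslin functional without adding computational power. Their key idea is that one random sample suffices for almost all parameters at once, so that \emph{measure-theoretic uniformity} in the sense of Sacks (\cite{Sacks}) keeps the effect of the new object under control. Our argument is loosely analogous, with a generic object in the role of the realiser. A single value of the generic accommodates a whole random sample of parameters, and it follows that the parameters on which the generic has an unavoidable effect form a small set of the ground model (Lemma \ref{unif}).

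\smallskip

Finally, Section \ref{DISC} shows that Theorem \ref{main} is optimal in one respect and lists some problems that our method leaves open.

\section{Preliminaries}\label{prelim}
We collect what we need about Hausdorff dimension in Section \ref{predim} and about forcing in Section \ref{preforce}. Our metatheory is $\ZFC$ and logarithms are to base $2$.

\subsection{Hausdorff dimension}\label{predim}
First of all, for $d\in\{1,2\}$ let $\D_k$ be the set of half-open dyadic cubes of side $2^{-k}$ in $[0,1)^d$, where $d$ will be clear from context. We identify a subset of $\D_k$ with its union, and write $Q_k(x)$ for the cube containing $x$. A measure on $\D_k$ induces one on $\D_j$ for $j\leq k$.

Let $s>0$ and $0\in\cS\subset\{0,\dots,k\}$. A measure $\mu$ on $\D_k$ is \emph{$(s,\cS)$-Frostman} if $\mu(Q)\leq 2^{-sj}$ for all $j\in\cS$ and $Q\in\D_j$. In particular, its total mass is at most $1$. The \emph{content} $\cH^s_{\cS}(W)$ of $W\subset\D_k$ is the least value of $\sum_i 2^{-sj_i}$ over covers of $W$ by cubes $Q_i\in\D_{j_i}$ with $j_i\in\cS$. Frostman's lemma, which here is the max-flow min-cut theorem for a finite tree, states that
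\begin{equation}\label{frost}
\cH^s_{\cS}(W)=\max\{\mu(W):\mu\text{ is $(s,\cS)$-Frostman}\}.
\end{equation}
We omit $\cS$ when it equals $\{0,\dots,k\}$. If $\sum_n\cH^s(W_n)<\infty$, then the set of points lying in infinitely many $W_n$ has Hausdorff dimension at most $s$. We also use Marstrand's inequality $\dim(E\times E)\geq 2\dim E$, valid for arbitrary sets (\cite{Mar}).

\smallskip

Secondly, we need Bourgain's projection theorem (\cite{Bou10}), in the form given by the planar case of \cite[Theorem 1]{He}. Put $\pi_y(x_1,x_2)=x_1+yx_2$, and let $N_\delta(P)$ be the least number of $\delta$-balls covering $P$.

\begin{thm}[Bourgain]\label{bourgain}
For $0<\alpha<1$ and $\kappa>0$, every sufficiently small $\eps>0$ has the following property for all sufficiently small $\delta>0$. Let $P\subset[0,1]^2$ satisfy $N_\delta(P)\geq\delta^{-2\alpha+\eps}$, and let $\lambda$ be a probability measure on $[0,1]$. Suppose that for all $\rho\geq\delta$ and all $x,y$,
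\[
N_\delta(P\cap B(x,\rho))\leq\delta^{-\eps}\rho^\kappa N_\delta(P)\quad\text{and}\quad\lambda(B(y,\rho))\leq\delta^{-\eps}\rho^\kappa .
\]
Then for all $y$ in a set of $\lambda$-measure at least $1-\delta^\eps$, every $P'\subset P$ with $N_\delta(P')\geq\delta^\eps N_\delta(P)$ satisfies $N_\delta(\pi_yP')\geq\delta^{-\alpha-\eps}$.
\end{thm}

Given $\alpha\in(0,1)$, we put $\kappa=\alpha/2$, fix such an $\eps<\alpha$, and define
\begin{equation}\label{consts}
\eta=\eps/10,\qquad\sigma=2\alpha-\eta,\qquad\beta=\alpha+\eps/2 .
\end{equation}
For a set of intervals $G\subset\D_k$, let $Z(G)$ be the set of pairs $(Q,I)$, consisting of a square and an interval from $\D_k$, such that $\pi_y(x)\in G+\Z$ for some $x\in Q$ and $y\in I$.

\begin{lemma}\label{proj}
Let $k$ be large and $|G|\leq 2^{\beta k}$. If $\mu$ is $\sigma$-Frostman on the squares and $\lambda$ is $\kappa$-Frostman on the intervals of $\D_k$, then $(\mu\times\lambda)(Z(G))\leq 2^{-\eta k}$.
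\end{lemma}
\begin{proof}
Put $\delta=2^{-k}$ and $Z=Z(G)$, and suppose $(\mu\times\lambda)(Z)>\delta^\eta$. The squares of mass below $\delta^3$ have total mass at most $\delta$. The others fall into at most $3k+1$ classes, within each of which masses agree up to a factor $2$. For some class $P$, the pairs $(Q,I)\in Z$ with $Q\in P$ have measure at least $\delta^{2\eta}$. Thus $\mu(P)\geq\delta^{2\eta}$ and $|P|\geq\delta^{-2\alpha+3\eta}$. Moreover, a ball of radius $\rho\in[\delta,1]$ meets a fraction $O(\delta^{-2\eta}\rho^\sigma)$ of the squares in $P$.

Let $P^I=\{Q\in P:(Q,I)\in Z\}$ and $Y=\{I:\mu(P^I)\geq\delta^{3\eta}\}$. Then $\lambda(Y)\geq\delta^{2\eta}-\delta^{3\eta}\geq\delta^{3\eta}$. Restrict $\lambda$ to $Y$, normalise it, and move the mass of each interval to its left endpoint. The resulting measure gives a $\rho$-ball mass $O(\delta^{-3\eta}\rho^\kappa)$ for $\rho\geq\delta$. Since $|P^I|\geq\delta^{3\eta}|P|/2$ for $I\in Y$, Theorem \ref{bourgain} provides $y\in I\in Y$ with $N_\delta(\pi_yP^I)\geq\delta^{-\alpha-\eps}$. However, $\pi_yP^I$ is a bounded set within distance $O(\delta)$ of $G+\Z$, so $N_\delta(\pi_yP^I)=O(\delta^{-\beta})$, a contradiction.
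\end{proof}

\subsection{Iterated forcing}\label{preforce}
Stronger conditions are smaller. We use the following standard facts (\cite{BJ,Sh}). Assume $\CH$ and let $(V_\delta)_{\delta\leq\omega_2}$ be the models obtained along a countable support iteration of proper forcings, each of size at most the continuum. Then cardinals are preserved, $\CH$ holds in $V_\delta$ for $\delta<\omega_2$, and $V_{\omega_2}$ is an extension of $V_\delta$ by the countable support iteration of the remaining forcings. Any $\aleph_1$ reals of $V_{\omega_2}$ lie in some $V_\delta$ with $\delta<\omega_2$. Finally, for any set of reals $E$ and function $f$ on the reals in $V_{\omega_2}$, there are unboundedly many $\delta<\omega_2$ such that $E\cap V_\delta\in V_\delta$ and the reals of $V_\delta$ are closed under $f$.

\smallskip

We also need Shelah's preservation theorem, as presented in \cite[\S5]{Gol} and \cite[\S6.1]{BJ}. Let $\mathcal{C}\subset\N^\N$ be closed. Let $\sqsubseteq$ be the union of an increasing sequence of relations $\sqsubseteq_m$ between $\mathcal{C}$ and the reals, arithmetical in a fixed parameter, such that each set $\{f:f\sqsubseteq_mx\}$ is closed. Assume that for each countable subset of $\mathcal{C}$ there is $x$ with $f\sqsubseteq x$ for all its members $f$. A real $x$ \emph{covers} a model $N$ if $f\sqsubseteq x$ for all $f\in\mathcal{C}\cap N$.

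\begin{defi}\label{defpres}
A forcing \emph{preserves $\sqsubseteq$} if the following holds. Let $N\prec H(\chi)$ be countable and contain the forcing and the parameter, and let $x$ cover $N$. Let $\dot f_0,\dots,\dot f_l\in N$ be names for elements of $\mathcal{C}$, and let $(p_m)_{m\in\N}\in N$ be a decreasing sequence such that $p_m$ forces $\dot f_i{\restriction}m=f_i^*{\restriction}m$ for $i\leq l$. Then some $N$-generic $q\leq p_0$ forces that $x$ covers the generic extension of $N$, and forces $\dot f_i\sqsubseteq_mx$ whenever $f_i^*\sqsubseteq_mx$.
\end{defi}

\begin{thm}[Shelah]\label{shelah}
A countable support iteration of proper forcings, each of which is forced to preserve $\sqsubseteq$, preserves $\sqsubseteq$.
\end{thm}

\section{Subrings and two combinatorial principles}\label{RING}
\subsection{Introduction}
No forcing is used in this section, which is organised as follows.
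\begin{itemize}
\item In Section \ref{princs}, we define tests and state $\CAP$ and $\REF$.
\item In Section \ref{sp}, we derive the sum-product theorem and solve the ring problem under these principles.
\end{itemize}
We fix the following scales for the rest of the paper. For real $i$ put $L(i)=2^{2^i}$, so that $L(i+1)=L(i)^2$. Let $e_0=10$, $e_{n+1}=2^{e_n+1}$ and $b_n=L(e_n)$. Then $\log b_{n+1}=b_n^2$, and for $n\geq1$ and $0\leq h\leq 2n$ we have
\begin{equation}\label{growth}
L(e_n-h)=b_n^{2^{-h}}=2^{2^{-h}b_{n-1}^2}\geq 2^{2b_{n-1}} .
\end{equation}

\subsection{The principles $\CAP$ and $\REF$}\label{princs}
Our tests consist of sets in which a random tuple has a fair chance of being `bad', whatever the distribution.

\begin{defi}[Tests]
A \emph{frame} consists of $d\in\{1,2\}$, an integer $r\geq2$, a set $A$ that is either the even or the odd positive integers, and sets $B_n\subset(\D_{b_{n+1}})^r$ for $n\in A$. Relative to a frame we define the following.
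\begin{enumerate}
\item[(a)] For $W\subset\D_{b_{n+1}}$, let $\theta(W)$ be the minimum of $\nu^r(B_n)$ over all probability measures $\nu$ on $W$, with $\theta(\emptyset)=1$.
\item[(b)] The set $W$ has \emph{grade $h$} if $\theta(W)\geq 2^{-L(e_n-h)}$.
\item[(c)] A \emph{test} is a sequence $(W_n)_{n\in A}$ with $W_n\subset\D_{b_{n+1}}$ such that, for every $h$, all but finitely many $W_n$ have grade $h$.
\item[(d)] A test \emph{catches} $x\in[0,1)^d$ if $x\in W_n$ for infinitely many $n$. It catches a set if it catches all its elements.
\end{enumerate}
\end{defi}
A set of grade $h$ also has every smaller grade, and its subsets have grade $h$. As an example, if $r=2$ and $B_n$ is the diagonal, then $\theta(W)=1/|W|$ for non-empty $W$, and tests are sequences of very short lists.

\begin{princ}[$\CAP$]
For any $X\subset[0,1)$ of size at most $\aleph_1$, there are $S_k\subset\D_k$ with $|S_k|\leq 2^{\sqrt k}$ such that each $x\in X$ lies in $S_k$ for all but finitely many $k$.
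\end{princ}

\begin{princ}[$\REF$]
For any frame and any $X\subset[0,1)^d$ that no test catches, there is $X_0\subset X$ of size at most $\aleph_1$ that no test catches.
\end{princ}

We will use the following properties of $\theta$ throughout. Item (b) says that a random sample is sufficient for estimating $\theta$.

\begin{lemma}\label{calc}
Fix a frame and let $n\in A$ be large in terms of $r$.
\begin{enumerate}
\item[(a)] A union of $M$ sets with $\theta\geq\tau$ has $\theta\geq\tau/M^r$. In particular, for $0\leq h\leq 2n$, a union of at most $2^{2^{b_{n-1}}}$ sets of grade $h$ has grade $h-1$.
\item[(b)] If all subsets of $W$ of size at most $g$ have $\theta\geq\tau$, then $\theta(W)\geq\tau-r^2/g$.
\item[(c)] For countably many tests, one test catches every point caught by any of them.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), a probability measure on the union gives one of the sets mass at least $1/M$, and we condition on that set. The second claim follows from \eqref{growth}.

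For (b), let $\nu$ be a probability measure on $W$ and let $\nu'$ be the empirical measure of $g$ independent samples from $\nu$. Then $(\nu')^r(B_n)\geq\tau$ always. On the other hand, $r$ uniform draws from the sample use distinct indices except with probability at most $r^2/g$. Hence the expectation of $(\nu')^r(B_n)$ is at most $\nu^r(B_n)+r^2/g$.

For (c), let the tests be $W^0,W^1,\dots$. Let $k(n)\leq n$ tend to infinity so slowly that $W^0_n,\dots,W^{k(n)}_n$ have grade $k(n)$ for large $n$. By (a), their unions form a test.
\end{proof}

\subsection{A sum-product theorem for arbitrary sets}\label{sp}
First of all, we explain how frames arise from conditions at single scales. For $\gamma>0$ let $\K=\{\lceil(1+\gamma)^i\rceil:i\in\N\}$, and put $\K_n=\K\cap[b_n,b_{n+1})$ and $\K_A=\bigcup_{n\in A}\K_n$. Note that $|\K_n|=O(b_n^2)$. Sets $C_k\subset(\D_k)^r$ for $k\in\K_A$ \emph{generate} the following frame: a tuple is in $B_n$ if, for some $k\in\K_n$, the cubes of $\D_k$ containing its members form a tuple in $C_k$.

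\begin{lemma}\label{merge}
Consider the frame generated by $(C_k)_{k\in\K_A}$.
\begin{enumerate}
\item[(a)] Let $0\in\cS_n\subset\{0,\dots,b_{n+1}\}$. Suppose that for large $n\in A$, every $(s,\cS_n)$-Frostman $\mu$ on $\D_{b_{n+1}}$ satisfies $\mu^r(C_k)\leq2^{-k}$ for all $k\in\K_n$. Then every test satisfies $\cH^s_{\cS_n}(W_n)\leq2^{-b_n/(2r)}$ for large $n$.
\item[(b)] If $Y_k\subset\D_k$ satisfies $(Y_k)^r\subset C_k$ for large $k\in\K_A$, then some test catches every point lying in infinitely many $Y_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the set $W_n$ has grade $1$ for large $n$. Thus, for $\mu$ as given,
\[
\mu(W_n)^r\,2^{-\sqrt{b_n}}\leq\mu^r(B_n)\leq 2^{1-b_n},
\]
and we apply \eqref{frost}. For (b), let $W_n=\bigcup_{k\in\K_n}Y_k$. For large $n$, each $Y_k$ in this union has $\theta=1$ as a subset of $\D_{b_{n+1}}$. Hence $\theta(W_n)\geq|\K_n|^{-r}$, and $r\log|\K_n|=O(\log b_n)$ is eventually below $b_n^{2^{-h}}$ for each $h$.
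\end{proof}

Secondly, we prove the main result of this section. The common neighbourhood argument in Step 1 is an instance of dependent random choice (\cite{FS}).

\begin{thm}[$\ZFC+\CAP+\REF$]\label{sumprod}
For each $\alpha\in(0,1)$ there is $c>0$ such that every $E\subset[0,1)$ with $\dim E=\alpha$ satisfies $\dim(E+E+E\cdot E+E\cdot E)\geq\alpha+c$.
\end{thm}
\begin{proof}
Take the constants from \eqref{consts}, and put $c=\eps/4$ and $\beta'=\alpha+c$. Let $F$ be the set $E+E\cdot E$ modulo $1$, and let $T$ be $F+F$ modulo $1$. It suffices to refute $\dim T<\beta'$. Assuming this inequality, choose $\beta_0>\dim T$ and $\gamma>0$ with $\beta_0(1+\gamma)<\beta'$, and let $\K$ be as above.

An \emph{$s$-cover} is a sequence $(G_k)_{k\in\K}$ of sets of intervals $G_k\subset\D_k$ with $|G_k|\leq2^{sk}$ for large $k$. A point \emph{escapes it on $A$} if it lies in $G_k$ for only finitely many $k\in\K_A$.

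\smallskip

\emph{Step 1: for each $\beta$-cover $(G_k)$ and either choice of $A$, some point of $F$ escapes on $A$.}
Put $Z_k=Z(G_k)$ and $r=\lceil4/\eta\rceil$. For a tuple $\vec Q$ of $r$ squares from $\D_k$, let $\Gamma(\vec Q)$ be the set of intervals $I$ with $(Q_i,I)\in Z_k$ for all $i$. Define
\[
C_k=\{\vec Q:\cH^\kappa(\Gamma(\vec Q))>2^{-\eta k/2}\}.
\]
Let $k$ be large and let $\mu$ be $\sigma$-Frostman. Let $Y^*$ be the set of $I$ such that $\mu\{Q:(Q,I)\in Z_k\}>2^{-\eta k/2}$. By Lemma \ref{proj} and \eqref{frost}, $\cH^\kappa(Y^*)\leq2^{-\eta k/2}$. So if $\vec Q\in C_k$, then $\Gamma(\vec Q)$ contains an interval outside $Y^*$. Summing over these intervals gives
\[
\mu^r(C_k)\leq2^k\cdot2^{-r\eta k/2}\leq2^{-k}.
\]
By Lemma \ref{merge}(a), any set caught by a test for the frame generated by $(C_k)$ has dimension at most $\sigma$. As $\dim(E\times E)\geq2\alpha>\sigma$, no test catches $E\times E$. By $\REF$, there is $X_0\subset E\times E$ of size at most $\aleph_1$ that no test catches. Applying $\CAP$ to both coordinates, we obtain sets of squares $S_k\subset\D_k$ with $|S_k|\leq2^{2\sqrt k}$ such that each $x\in X_0$ lies in $S_k$ for large $k$.

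Now let $D_k$ be the union of the sets $\Gamma(\vec Q)$ for $\vec Q\in(S_k)^r\setminus C_k$. Then $\cH^\kappa(D_k)\leq2^{2r\sqrt k-\eta k/2}$, which is summable. Since $\dim E>\kappa$, some $y\in E$ lies in only finitely many $D_k$. Put
\[
Y_k=\{Q\in S_k:(Q,Q_k(y))\in Z_k\}.
\]
Every $\vec Q\in(Y_k)^r$ has $y\in\Gamma(\vec Q)$, so $(Y_k)^r\subset C_k$ whenever $y\notin D_k$. By Lemma \ref{merge}(b), some $x\in X_0$ lies in $Y_k$ for only finitely many $k\in\K_A$. As $x\in S_k$ for large $k$, we have $(Q_k(x),Q_k(y))\notin Z_k$ for large $k\in\K_A$. Thus $\pi_y(x)$ modulo $1$ is a point of $F$ that escapes on $A$.

\smallskip

\emph{Step 2: combining the even and the odd scales.}
Since $\dim T<\beta_0$, there is a family of dyadic intervals with $\sum|I|^{\beta_0}\leq1$ covering each point of $T$ infinitely often. For consecutive elements $k<k^+$ of $\K$, at most $2^{\beta_0k^+}$ of these intervals have length in $(2^{-k^+},2^{-k}]$. Enlarging them to length $2^{-k}$, we obtain a $\beta'$-cover $(G_k)$ such that each point of $T$ lies in infinitely many $G_k$.

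For $J\in\D_k$, let $G_k^J$ be the set of $I\in\D_k$ such that $I+J$ meets $G_k+\Z$. Then $|G^J_k|\leq2|G_k|$. Now put $r=\lceil12/\eps\rceil$ and $C_k=\bigcup_J(G^J_k)^r$, and consider the frame generated by $(C_k)$ with $A$ the even numbers. Let $\cS_n=\{0\}\cup\K_n$. If $n$ is large, $\mu$ is $(\beta,\cS_n)$-Frostman and $k\in\K_n$, then
\[
\mu^r(C_k)\leq2^k\,(2\cdot2^{-\eps k/4})^r\leq2^{-k}.
\]
By Lemma \ref{merge}(a), every test has $\cH^\beta_{\cS_n}(W_n)<1$ for large $n$. So $W_n$ is covered by using at most $2^{\beta k}$ intervals from $\D_k$ for each $k\in\K_n$. By Step 1, no test catches $F$. By $\REF$, there is $F_0\subset F$ of size at most $\aleph_1$ that no test catches. Let $(S_k)$ be given by $\CAP$ for $F_0$.

The sets $\bigcup_{J\in S_k}G^J_k$ form a $\beta$-cover. By Step 1, some $v\in F$ escapes it on the odd numbers. Hence, for \emph{every} $u\in F_0$, the point $u+v$ modulo $1$ escapes $(G_k)$ on the odd numbers. Next, Lemma \ref{merge}(b) applies to $Y_k=G_k^{Q_k(v)}$. It yields \emph{some} $u\in F_0$ for which $u+v$ modulo $1$ escapes $(G_k)$ on the even numbers. This point of $T$ lies in only finitely many $G_k$, a contradiction.
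\end{proof}

\begin{cor}[$\ZFC+\CAP+\REF$]\label{rings}
Every subring of $\R$ has dimension $0$ or $1$.
\end{cor}
\begin{proof}
Given a subring $R$, the ring $R+\Z$ and the set $E=(R+\Z)\cap[0,1)$ have the same dimension as $R$. Since $E+E+E\cdot E+E\cdot E\subset R+\Z$, Theorem \ref{sumprod} excludes $0<\dim R<1$.
\end{proof}

\section{Forcing and uniformity}\label{FORCE}
\subsection{Introduction}
In this section, we construct a model of $\CAP+\REF$. We define a forcing $\FF$ in Section \ref{back}, prove the uniformity lemma in Section \ref{uni}, and iterate $\FF$ in Section \ref{model}.

\smallskip

A condition is a tree whose branches are sequences of lists, and a node is large if any moderate number of strings can still be put on the lists. This notion of largeness goes back to Goldstern--Shelah (\cite{GS}), and the proof of Lemma \ref{read} is the usual rank argument for tree forcings (compare \cite[\S7.3]{BJ}). Related models in which sets of size $\aleph_1$ keep their Hausdorff measure are due to Shelah--Stepr\={a}ns (\cite{SS}). The feature specific to $\FF$ is that each level has two kinds of coordinates. The `high' ones have room for a random sample, and the others are so short that we can count the demands made on them.

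\subsection{Background definitions and lemmas}\label{back}
For $n\geq1$ let $I_n$ be the set of integers in $(e_{n-1},e_n]$. Put
\[
w_i=2^{L(i-2)},\qquad u_i=2^{L(i-3)},\qquad v_n=\min_{i\in I_n}u_i=2^{b_{n-1}^{1/4}} .
\]

\begin{defi}[Options and demands]
Let $n\geq1$ and let $h\geq0$ be real.
\begin{enumerate}
\item[(a)] An \emph{option} at level $n$ is a tuple $(S_i)_{i\in I_n}$, where $S_i$ is a set of at most $w_i$ intervals from $\D_{L(i)}$.
\item[(b)] A coordinate $i\in I_n$ is \emph{$h$-high} if $i>e_n-h$.
\item[(c)] An \emph{$h$-demand} is a tuple $(F_i)_{i\in I_n}$ with $F_i\subset\D_{L(i)}$, where $|F_i|\leq u_i^h$ if $i$ is $h$-high and $|F_i|\leq v_n^h$ otherwise.
\item[(d)] A set of options is \emph{$h$-large} if every $h$-demand is contained in one of its members.
\end{enumerate}
Inclusions and unions of tuples are taken coordinatewise.
\end{defi}
The set of all options at level $n$ is $n$-large, and an $h$-large set is $h'$-large for $h'\leq h$. The next lemma follows by multiplying the bounds on $|F_i|$.

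\begin{lemma}\label{dem}
Let $0<c\leq h$.
\begin{enumerate}
\item[(a)] A union of at most $v_n^c$ many $(h-c)$-demands is an $h$-demand.
\item[(b)] The same holds for at most $2^{cL(e_n-h-3)}$ many $(h-c)$-demands that agree on all coordinates that are not $(h-c)$-high.
\end{enumerate}
\end{lemma}
In particular, if $h\geq1$ and an $h$-large set is split in two, then one part is $(h-1)$-large. Otherwise, each part would fail to meet some $(h-1)$-demand, and no member would contain the union of these two demands.

\begin{defi}[The forcing $\FF$]
A \emph{node of height $n$} is a sequence of options at levels $1,\dots,n-1$. In a tree $p$ of nodes, a node $t$ is \emph{$h$-large} if the set of options $o$ with $t^\frown o\in p$ is $h$-large. It is \emph{idle} if there is exactly one such option. A condition of $\FF$ is a non-empty tree without terminal nodes in which, for every $h$, all but finitely many nodes are $h$-large. The order is inclusion.
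\end{defi}
Conditions are finitely branching and have finitely many idle nodes. We write $p_t$ for the set of nodes of $p$ comparable with $t$. We say that $p$ meets an open set $D\subset\FF$ \emph{on a level} if there is $K$ such that $p_t\in D$ for all $t\in p$ of height $K$. Deciding a name on a level is defined similarly. Both properties pass to stronger conditions.

\begin{lemma}\label{read}
Let $H\geq1$, and let all nodes of $p\in\FF$ of height at least $j$ be $(H+1)$-large. Given countably many dense open sets, there is $q\leq p$ that meets each of them on a level, has the same nodes of height at most $j$ as $p$, and has only $H$-large nodes of height at least $j$.
\end{lemma}
\begin{proof}
First consider one dense open set $D$. Choose $h(\ell)\geq H+1$ tending to infinity such that all nodes of height $\ell\geq j$ are $h(\ell)$-large. Call a node $t$ of height at least $j$ \emph{good} if some $p'\leq p_t$ in $D$ has only $H$-large nodes from $t$ upwards. The \emph{winning} nodes form the least set that contains the good nodes, and contains a node of height $\ell\geq j$ whenever its winning successors form an $(h(\ell)-1)$-large set.

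Suppose some node $t$ of height $j$ is not winning. The non-winning successors of a non-winning node of height $\ell$ form an $(h(\ell)-1)$-large set. So there is a condition below $p_t$ with no winning node of height at least $j$. Extend it to $p'\in D$. Every sufficiently high node of $p'$ is good, a contradiction.

Thus all nodes of height $j$ are winning. Starting from them, keep the successors that entered the inductive definition at an earlier stage, until a good node is reached, and there attach a witness $p'$. By K\"onig's lemma only finitely many witnesses are attached, so the result is a condition as required.

For dense open sets $D_0,D_1,\dots$, let $q_0$ be obtained as above for $D_0$. Given $q_m$, choose $j_{m+1}>j_m$ (where $j_0=j$) from which on all nodes of $q_m$ are $(H+m+2)$-large. Apply the first part with $j_{m+1}$, $H+m+1$ and $D_{m+1}$ to get $q_{m+1}$. Then $q=\bigcap_mq_m$ is as required.
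\end{proof}

\begin{lemma}\label{basic}
The forcing $\FF$ is proper and has size continuum. It adds sets $S_k\subset\D_k$ with $|S_k|\leq2^{\sqrt k}$ such that each $x\in[0,1)$ of the ground model lies in $S_k$ for large $k$.
\end{lemma}
\begin{proof}
Given a countable $N\prec H(\chi)$ containing $p$, carry out the last paragraph of the previous proof for the dense open sets in $N$, taking each single step inside $N$. The resulting condition is $N$-generic.

The generic branch provides a set $S^*_i\subset\D_{L(i)}$ of size at most $w_i$ for each $i>e_0$. Given $x$ and $p$, keep at every $2$-large node only the options containing $(\{Q_{L(i)}(x)\})_{i\in I_n}$. By Lemma \ref{dem}(a), an $h$-large node with $h\geq2$ remains $(h-1)$-large, so this is a condition. By density, $x\in S_i^*$ for large $i$. For $L(i-1)<k\leq L(i)$, let $S_k$ consist of the intervals in $\D_k$ that meet $S_i^*$. Then $|S_k|\leq w_i\leq2^{\sqrt k}$.
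\end{proof}

\subsection{The uniformity lemma}\label{uni}
We fix a frame for the rest of this subsection. All $n,j\in A$ are assumed large in terms of $r$. We say that $p$ has \emph{profile $h$ from $j$} if each of its nodes of height $\ell\geq j$ is idle or $h(\ell)$-large.

\begin{lemma}[Uniformity]\label{unif}
Let $n\in A$, and let $p$ have profile $h$ from $n$, where $h\geq9$ and $a:=h(n)\leq n$. Suppose that $p$ decides $\dot W\subset\D_{b_{n+1}}$ on a level and forces that $\dot W$ has grade $a+5$. Then there is $U\subset\D_{b_{n+1}}$ of grade $a-3$ with the following property. For each cube $\xi\notin U$, some $p'\leq p$ forces $\xi\notin\dot W$, has the same nodes of height at most $n$ as $p$, and has profile $h-2^{-n}$ from $n$.
\end{lemma}
\begin{proof}
Put $c=2^{-n}$, and let $p$ decide $\dot W$ at height $K>n$. We define sets $U_t$ by downward recursion for $t\in p$ of height $\ell\in[n,K]$. If $\ell=K$, then $U_t$ is the value of $\dot W$ decided by $p_t$. If $\ell<K$ and $t$ is idle with successor $t'$, then $U_t=U_{t'}$. Otherwise,
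\[
U_t=\big\{\xi:\{o:t^\frown o\in p\text{ and }\xi\notin U_{t^\frown o}\}\text{ is not $(h(\ell)-c)$-large}\big\}.
\]
Let $U$ be the union of the $U_t$ for $t$ of height $n$. If $\xi\notin U$, we obtain $p'$ by deleting the nodes $t$ of height in $(n,K]$ with $\xi\in U_t$, together with their extensions. It remains to estimate $\theta(U)$.

\smallskip

Let $t$ be a non-idle node of height $\ell\in[n,K)$. For each $\xi\in U_t$, fix an $(h(\ell)-c)$-demand $F^\xi$ such that $\xi\in U_{t^\frown o}$ for every $o\supset F^\xi$ with $t^\frown o\in p$. The main point is that a whole sample can be served at once:
\begin{equation}\label{serve}
\text{if $\textstyle\bigcup_{\xi\in Y}F^\xi$ is an $h(\ell)$-demand, then $Y\subset U_{t^\frown o}$ for some $t^\frown o\in p$.}
\end{equation}
Put $\tau=2^{-L(e_n-a-5)}$, so that $\theta(U_t)\geq\tau$ at height $K$.

First, let $\ell>n$. By Lemma \ref{dem}(a), \eqref{serve} applies to every $Y\subset U_t$ of size at most $g_\ell=\lfloor v_\ell^c\rfloor$. By Lemma \ref{calc}(b), the least value of $\theta(U_t)$ drops by at most $r^2/g_\ell$ in passing from height $\ell+1$ to height $\ell$. Now $\log v_\ell^c=2^{-n}b_{\ell-1}^{1/4}$ and $\log(1/\tau)\leq b_n^{1/32}$, so $\sum_{\ell>n}r^2/g_\ell\leq\tau/4$. Hence $\theta(U_t)\geq3\tau/4$ at height $n+1$.

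Secondly, let $t$ have height $n$. If $t$ is not idle, divide $U_t$ into \emph{classes} according to the restriction of $F^\xi$ to the coordinates that are not $(a-c)$-high. If $t$ is idle, regard $U_t$ as one class. By Lemma \ref{dem}(b), \eqref{serve} applies to all subsets of a class of size at most $g=\lfloor2^{cL(e_n-a-3)}\rfloor$. Since $L(e_n-a-3)=(\log(1/\tau))^4$, \eqref{growth} gives $r^2/g\leq\tau/4$. By Lemma \ref{calc}(b), each class has $\theta\geq\tau/2$.

Finally, we count the classes. A coordinate that is not $(a-c)$-high satisfies $i\leq e_n-a+1$, and there $|F^\xi_i|\leq v_n^n\leq2^{b_{n-1}}$. So the logarithm of the number of classes at one node is at most
\[
\sum_{i\leq e_n-a+1}2L(i)\,2^{b_{n-1}}\leq4\cdot2^{b_{n-1}}L(e_n-a+1).
\]
The logarithm of the number of nodes of height $n$ is at most $\sum_{i\leq e_{n-1}}2L(i)w_i\leq2^{b_{n-1}}$. By \eqref{growth}, the total number $M$ of classes therefore satisfies $r\log M\leq L(e_n-a+2)$. By Lemma \ref{calc}(a), $\theta(U)\geq\tau/(2M^r)\geq2^{-L(e_n-a+3)}$.
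\end{proof}

Next, we apply the lemma to all terms of a test in turn.

\begin{defi}
A quadruple $\pi=(p,\dot W,h,j)$ is \emph{prepared} if $j\in A$, the name $\dot W$ is a name for a sequence $(\dot W_n)_{n\in A}$ with $\dot W_n\subset\D_{b_{n+1}}$, and the following hold.
\begin{enumerate}
\item[(a)] We have $10\leq h(n)\leq n$ for $n\geq j$, and $h$ tends to infinity.
\item[(b)] The condition $p$ has profile $h$ from $j$.
\item[(c)] For $n\in A$ with $n\geq j$, the condition $p$ decides $\dot W_n$ on a level and forces that it has grade $h(n)+5$.
\end{enumerate}
\end{defi}
Let $\pi$ be prepared and let $n\in A$ with $n\geq j$. A \emph{history up to $n$} is a sequence $\zeta=(\xi_m)_{m\in A\cap[j,n)}$ with $\xi_m\in\D_{b_{m+1}}$. Since the last index is at most $n-2$, there are at most $2^{4b_{n-1}}$ such histories. We define by recursion which histories are \emph{admissible}, together with conditions $p^\zeta$.

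The empty history is admissible, with condition $p$. If $\zeta$ is admissible up to $n$, apply Lemma \ref{unif} to $p^\zeta$, the name $\dot W_n$, and the profile $h-\sum_{m\in A\cap[j,n)}2^{-m}$. This yields a set $U^\zeta$ of grade $h(n)-4$. The history $\zeta^\frown\xi$ is admissible if $\xi\notin U^\zeta$, and its condition is the $p'$ provided by the lemma. Thus, for admissible $\zeta=(\xi_m)$,
\begin{equation}\label{scheme}
\parbox{0.85\textwidth}{$p^\zeta\leq p$ has the same nodes of height at most $j$ as $p$, has profile $h-1$ from $j$, has no new idle nodes, and forces $\xi_m\notin\dot W_m$ for each $m$.}
\end{equation}
Let $U^\pi_n$ be the union of the $U^\zeta$ for $\zeta$ admissible up to $n$. By Lemma \ref{calc}(a), it has grade $h(n)-5$. A point $x$ is \emph{safe} for $\pi$ if $x\notin U_n^\pi$ for all $n\in A$ with $n\geq j$. In that case all \emph{histories of $x$}, given by $\xi_m=Q_{b_{m+1}}(x)$, are admissible.

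\smallskip

To apply Theorem \ref{shelah}, we code a test together with a \emph{modulus}, that is, a function $M$ such that $W_n$ has grade $H$ whenever $H\in\N$ and $n\geq M(H)$. These codes form a closed set $\mathcal{C}$. We write $f\sqsubseteq_mx$ if the test coded by $f$ has $x\notin W_n$ for all $n\geq m$, which is a closed condition on $f$. Thus $x$ covers $N$ exactly when no test in $N$ catches $x$.

\begin{lemma}\label{safe}
Let $x$ cover $N$. Let $(\Pi_j)\in N$ be a sequence, defined for large $j\in A$, where $\Pi_j$ is a set of at most $2^{4b_{j-1}}$ prepared quadruples with last entry $j$. Suppose that all functions $h$ occurring in $\Pi_j$ are bounded below by a number $H(j)$, where $H(j)\to\infty$. Then for large $j$, the point $x$ is safe for all members of $\Pi_j$.
\end{lemma}
\begin{proof}
Let $U_n$ be the union of the sets $U_n^\pi$ for $\pi\in\Pi_j$ and $j\leq n$. Let $m(n)$ be the least value of $h(n)$ among these $\pi$. Then $m(n)\to\infty$, because each $h$ tends to infinity and only finitely many of them take a value below a given bound. By Lemma \ref{calc}(a), $U_n$ has grade $m(n)-6$. So $(U_n)$ is a test in $N$, and $x\notin U_n$ for large $n$.
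\end{proof}

\begin{thm}\label{preserve}
For every frame, $\FF$ preserves $\sqsubseteq$.
\end{thm}
\begin{proof}
Let $N$, $x$, $(p_m)$ and $\dot f_0,\dots,\dot f_l$ be as in Definition \ref{defpres}. Let $m_i$ be least with $f_i^*\sqsubseteq_{m_i}x$. Let $\dot W_n$ be the union of the $n$-th terms of the tests coded by those $\dot f_i$ with $m_i\leq n$. Then $\dot W\in N$ is a name for a test, and for each $n$ some $p_m$ decides $\dot W_n$ and forces $x\notin\dot W_n$. We need an $N$-generic $q\leq p_0$ forcing that $x\notin\dot W_n$ for all $n$, and that no test with a name in $N$ catches $x$.

Enumerate the dense open sets in $N$ as $D_0,D_1,\dots$, and the names in $N$ for tests with moduli as $\dot T^0,\dot T^1,\dots$. We construct prepared quadruples $\pi_k=(q_k,\dot W^k,h_k,j_k)\in N$ such that
\begin{equation}\label{inv}
\text{$x$ is safe for $\pi_k$,\quad $h_k\geq k+10$,\quad and $q_k$ forces $x\notin\dot W^k_n$ for $n<j_k$.}
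\end{equation}
We use the following observation twice. If a condition decides each value of a modulus on a level, then only finitely many values are possible for each argument. So there is a function in the ground model, tending to infinity, that is forced to bound the grades of the test from below.

\smallskip

\emph{The first quadruple.} We work in $N$. The sequence $(p_m)$ decides every value of the moduli of the $\dot f_i$. Hence there are numbers $H(j)\leq j$ tending to infinity such that, for large $j\in A$, some $p_m$ decides $\dot W_n$ for $n<j$ and forces that $\dot W_n$ has grade $H(j)+5$ for all $n\geq j$. By Lemma \ref{read}, extend this $p_m$ to a condition that decides on a level each $\dot W_n$ and each value of a modulus for $\dot W$. Then restrict it to a node so high that all nodes from there upwards are $H(j)$-large. The nodes below are now idle.

By the observation, the resulting condition $p$ is part of a prepared quadruple $(p,\dot W,h,j)$ with $h\geq H(j)$. Let $\Pi_j$ consist of this quadruple. By Lemma \ref{safe}, it satisfies \eqref{inv} with $k=0$ when $j$ is large, and we take it as $\pi_0$.

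\smallskip

\emph{The step from $k$ to $k+1$.} Again we work in $N$. Let $j\in A$ be large, in particular above $j_k$ and above the heights of all idle nodes of $q_k$. Put $H(j)=\min_{n\geq j}h_k(n)-2$, which tends to infinity with $j$. Let $\zeta$ be an admissible history up to $j$ for $\pi_k$. By \eqref{scheme}, all nodes of $q_k^\zeta$ of height at least $j$ are $(H(j)+1)$-large. Lemma \ref{read} gives $p\leq q_k^\zeta$, with the same nodes of height at most $j$ and only $H(j)$-large nodes of height at least $j$, that meets $D_k$ on a level and decides on a level each term of $\dot T^k$ and each value of its modulus.

Choose $j'\geq j$ such that $p$ forces $\dot T^k_n$ to have grade $H(j)+6$ for all $n\geq j'$. Define
\[
\dot W'_n=\dot W^k_n\ \text{ for }n<j',\qquad\dot W'_n=\dot W^k_n\cup\dot T^k_n\ \text{ for }n\geq j'.
\]
By Lemma \ref{calc}(a), $p$ forces $\dot W'_n$ to have grade $H(j)+5$ for $n\geq j$. By the observation, there is $h'\geq H(j)$ such that $(p,\dot W',h',j)$ is prepared. Let $\Pi_j$ consist of these quadruples, one for each admissible $\zeta$.

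Now take $j$ so large that Lemma \ref{safe} applies and $H(j)\geq k+11$. The history of $x$ up to $j$ is admissible, because $x$ is safe for $\pi_k$. Let $\pi_{k+1}$ be the corresponding member of $\Pi_j$. It belongs to $N$, and it satisfies \eqref{inv} by \eqref{scheme} and the induction hypothesis.

\smallskip

\emph{The limit.} Let $q=\bigcap_kq_k$. It has the same nodes of height at most $j_k$ as $q_k$. For $k\geq1$, its nodes of height in $[j_k,j_{k+1})$ are $(k+9)$-large, so $q$ is a condition below $p_0$. It is $N$-generic, since each $q_{k+1}\in N$ meets $D_k$ on a level. The sets $\dot W^k_n$ increase with $k$, and $j_k\to\infty$, so $q$ forces $x\notin\dot W^k_n$ for all $n$ and $k$. In particular, it forces that $x\notin\dot W_n$ for all $n$, and that no $\dot T^k$ catches $x$.
\end{proof}

\subsection{The construction of the model}\label{model}
\begin{thm}\label{both}
Assume $\CH$. The countable support iteration of $\FF$ of length $\omega_2$ forces $\CAP$, $\REF$ and $2^{\aleph_0}=\aleph_2$.
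\end{thm}
\begin{proof}
We use the notation of Section \ref{preforce}. Any $\aleph_1$ reals of $V_{\omega_2}$ lie in some $V_\delta$ with $\delta<\omega_2$, so $\CAP$ holds by Lemma \ref{basic}. As $\CAP$ contradicts $\CH$, the continuum is $\aleph_2$.

For $\REF$, fix in $V_{\omega_2}$ a frame and a set $X$ that no test catches. Choose for each test a point of $X$ that it does not catch. There is $\delta<\omega_2$ such that $V_\delta$ contains the frame and $X_0=X\cap V_\delta$, and is closed under this choice. Then $|X_0|\leq\aleph_1$, and no test in $V_\delta$ catches $X_0$. By Lemma \ref{calc}(c), for any countably many tests in $V_\delta$, some point of $X_0$ is caught by none of them. So $\sqsubseteq$ satisfies the assumptions of Section \ref{preforce} in $V_\delta$, and by Shoenfield absoluteness in the later models.

Work in $V_\delta$. By Theorems \ref{shelah} and \ref{preserve}, the rest of the iteration preserves $\sqsubseteq$. Let $p$ be a condition and $\dot f$ a name for a code of a test. Take a countable $N\prec H(\chi)$ containing these objects, the iteration and the frame. Some $x\in X_0$ covers $N$, so some $q\leq p$ forces that $\dot f$ does not catch $x$. By density, no test in $V_{\omega_2}$ catches $X_0$.
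\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The consistency statement follows from Theorem \ref{both} and Corollary \ref{rings}. Independence follows since $\CH$ implies that there are subfields of intermediate dimension (\cite{Mau}).
\end{proof}

\section{Discussion and conclusion}\label{DISC}
\subsection{Two observations}
First of all, Edgar and Miller prove more for Borel subrings, namely that one of positive dimension equals $\R$. This stronger dichotomy is false for arbitrary subrings in $\ZFC$, by the following well-known argument. Write a transcendence basis of $\R$ as an increasing union of proper subsets $T_n$. The relative algebraic closures of the fields $\Q(T_n)$ are proper subfields with union $\R$. One of them has positive outer measure, and hence dimension $1$. In this sense, the conclusion of Theorem \ref{main} cannot be improved.

\smallskip

Secondly, $\CH$ trivially implies $\REF$, so $\CAP$ cannot be dropped from Corollary \ref{rings}. The role of $\CAP$ is to make the order of choices irrelevant. In Step 1 of Theorem \ref{sumprod}, it lets us choose $y$ after all $\aleph_1$ points of $X_0$, and $\REF$ then provides one $x\in X_0$ that behaves as if it had been chosen after $y$. For Borel sets, this exchange is Fubini's theorem.

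\subsection{Open problems}
Davies also used $\CH$ to construct a planar set of dimension $1$ all of whose projections have dimension $0$ (\cite{Dav}), and Slaman has asked whether $\ZFC$ suffices (\cite{Open}). Our argument does not address this, since it handles one fixed cover, whereas the cover of a projection depends on its direction. The strongest form of the question is as follows.

\begin{problem}
Is it consistent with $\ZFC$ that every $E\subset\R^2$ satisfies $\dim\pi_yE=\min(\dim E,1)$ for almost all $y$?
\end{problem}

Finally, our use of countable support fixes the size of the continuum.

\begin{problem}
Is it consistent with $2^{\aleph_0}>\aleph_2$ that every subring of $\R$ has dimension $0$ or $1$?
\end{problem}

\begin{thebibliography}{99}
\bibitem{Open} G.~Barmpalias et al., \emph{Open problems in mathematical logic}, arXiv:2608.26628 (2026).
\bibitem{BJ} T.~Bartoszy\'nski and H.~Judah, \emph{Set theory: on the structure of the real line}, A K Peters, 1995.
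\bibitem{Bou03} J.~Bourgain, \emph{On the Erd\H{o}s--Volkmann and Katz--Tao ring conjectures}, Geom. Funct. Anal. \textbf{13} (2003), 334--365.
\bibitem{Bou10} J.~Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010), 193--236.
\bibitem{Dav} R.~O.~Davies, \emph{Two counterexamples concerning Hausdorff dimensions of projections}, Colloq. Math. \textbf{42} (1979), 53--58.
\bibitem{EM} G.~A.~Edgar and C.~Miller, \emph{Borel subrings of the reals}, Proc. Amer. Math. Soc. \textbf{131} (2003), 1121--1129.
\bibitem{EV} P.~Erd\H{o}s and B.~Volkmann, \emph{Additive Gruppen mit vorgegebener Hausdorffscher Dimension}, J. Reine Angew. Math. \textbf{221} (1966), 203--208.
\bibitem{Fal} K.~J.~Falconer, \emph{Rings of fractional dimension}, Mathematika \textbf{31} (1984), 25--27.
\bibitem{FS} J.~Fox and B.~Sudakov, \emph{Dependent random choice}, Random Structures Algorithms \textbf{38} (2011), 68--99.
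\bibitem{Gol} M.~Goldstern, \emph{Tools for your forcing construction}, Set theory of the reals, Israel Math. Conf. Proc. \textbf{6} (1993), 305--360.
\bibitem{GS} M.~Goldstern and S.~Shelah, \emph{Many simple cardinal invariants}, Arch. Math. Logic \textbf{32} (1993), 203--221.
\bibitem{He} W.~He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. \textbf{7} (2020), 271--317.
\bibitem{Mar} J.~M.~Marstrand, \emph{The dimension of Cartesian product sets}, Proc. Cambridge Philos. Soc. \textbf{50} (1954), 198--202.
\bibitem{Mau} R.~D.~Mauldin, \emph{Subfields of $\R$ with arbitrary Hausdorff dimension}, Math. Proc. Cambridge Philos. Soc. \textbf{161} (2016), 157--165.
\bibitem{NS} D.~Normann and S.~Sanders, \emph{On the logical and computational properties of the Vitali covering theorem}, Ann. Pure Appl. Logic, doi:10.1016/j.apal.2024.103505.
\bibitem{Sacks} G.~E.~Sacks, \emph{Measure-theoretic uniformity in recursion theory and set theory}, Trans. Amer. Math. Soc. \textbf{142} (1969), 381--420.
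\bibitem{Sh} S.~Shelah, \emph{Proper and improper forcing}, 2nd ed., Springer, 1998.
\bibitem{SS} S.~Shelah and J.~Stepr\={a}ns, \emph{Comparing the uniformity invariants of null sets for different measures}, Adv. Math. \textbf{192} (2005), 403--426.
\end{thebibliography}
\end{document}
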